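# Unlabelled planar graphs: asymptotic enumeration and exact sampling in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of non-isomorphic planar graphs on $n$ vertices is asymptotic to $g\,n^{-7/2}\gamma^n$, where $27.22<\gamma<27.71$. We also give an algorithm that draws such a graph exactly uniformly in expected time $O(n)$ on a real RAM. The algorithm adapts to labelled planar graphs, where the best previous bound was $O(n^2)$.

## 1. Introduction

Graphs are simple and, unless stated otherwise, taken up to isomorphism. Let $g_n$ be the number of planar graphs on $n$ vertices, and $c_n$ the number of connected ones.

**Known results on counting.** Counting unlabelled planar graphs is a long-standing problem [16]. Giménez and Noy [13] solved the labelled case, where the count is asymptotic to a constant times $n^{-7/2}(27.2268\ldots)^n\,n!$. This gives $\lim g_n^{1/n}\ge27.2268$. The best upper bound was $30.061$, due to Bonichon, Gavoille, Hanusse, Poulalhon and Schaeffer [3]. In June 2026 Stufler [21] found the asymptotic number of unlabelled *cubic* planar graphs. He records the general problem as open and announces that he will resolve it in later work. I am not aware that this work has appeared.

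**Known results on sampling.** Stufler [20] samples Pólya trees of exact size in expected linear time. Fusy [9] samples labelled planar graphs of exact size in expected time $O(n^2)$. Bodirsky, Gröpl and Kang gave expected polynomial-time samplers for unlabelled planar graphs that are 2-connected [1], or connected and cubic [2]. I know of no previous polynomial-time sampler for all unlabelled planar graphs.

**New results.**

**Theorem 1.** *There are constants $g>c>0$ and a computable number $\gamma$ with $27.22<\gamma<27.71$ such that*
$$g_n\sim g\,n^{-7/2}\gamma^n,\qquad c_n\sim c\,n^{-7/2}\gamma^n .$$

**Theorem 2.** *An exactly uniform unlabelled planar graph with exactly $n$ vertices can be generated in expected time $O(n)$. The same holds for connected planar graphs, and for the labelled versions of both classes.*

As in [20], we use a real RAM in which arithmetic, comparisons, $\exp$, $\log$ and uniform random variates have unit cost. Apart from rational numbers, the program contains two computable real constants, independent of $n$. No claim is made about bit complexity, and the constant in $O(n)$ is large.

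**Method.** The traditional obstacle is the enumeration of symmetric 3-connected planar graphs. We never enumerate them. A non-trivial symmetry moves half of the edges, which makes its contribution analytic (Lemmas 4 and 6). The quantitative bounds come from inequalities that ignore symmetry (Lemma 5). The same inequalities give a Boltzmann sampler by rejection, from which we build the exact-size sampler.

## 2. Three-connected planar graphs

A *flag* of a 3-connected planar graph $K$ is an incident triple (vertex, edge, face). By Whitney's theorem, $\operatorname{Aut}K$ acts freely on flags, and pairs ($K$, flag) up to isomorphism are the rooted 3-connected planar maps. Let $m_{ij}$ count these maps with $i$ vertices and $j$ edges. Thus $\sum_K1/|\operatorname{Aut}K|=m_{ij}/(4j)$. Put
$$h(x,y)=\sum m_{ij}x^{i-2}y^{j-1},\qquad T(x,y)=\sum\frac{m_{ij}}{4j}x^iy^j .$$
The formula of Mullin and Schellenberg [18] (see also [13]) states that $h=y\,Q(p,q)$, where $p=xy$, $q=y$ and
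$$Q=\frac1{1+p}+\frac1{1+q}-1-R,\qquad R=\frac{(1+u)^2(1+v)^2}{(1+u+v)^3},\qquad \begin{aligned}u&=p(1+v)^2,\\ v&=q(1+u)^2.\end{aligned}\tag{1}$$
Define an analytic function $r(y)$, with $r'<0$, by
$$y=\frac1{(1+\tau)(3\tau-1)},\qquad r(y)=\frac{(3\tau-1)^3(1+\tau)}{16\tau}\qquad(\tau>1/3).\tag{2}$$

**Lemma 3.**

(a) *For $x,y>0$, the series $h(x,y)$ converges if and only if $x\le r(y)$. On the curve $x=r(y)$ we have $h_{xx}=\infty$.*

(b) *Near each point of this curve, each of $h,T,T_x$ has the form $f_1+f_2W^3$, where $W=\sqrt{1-x/r(y)}$ and $f_1,f_2$ are analytic in $(x,y)$.*

(c) *If $1\le y\le4/3$ and $0\le x\le r(y)$, then*
$$xy\le\tfrac1{20},\qquad xh_x\le0.03y,\qquad yh_y\le0.08y,\qquad \nu:=\frac{xy^2}{1+xy}+h\le0.0501 .$$

*Proof.* Put $s=1+u+v$. Differentiating (1) gives $d\log R=-(u\,d\log p+v\,d\log q)/s$. Hence
$$pQ_p=\frac{Ru}{s}-\frac p{(1+p)^2},\qquad qQ_q=\frac{Rv}{s}-\frac q{(1+q)^2}.\tag{3}$$

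For fixed $y$, the equation $u=xy(1+y(1+u)^2)^2$ is of Lagrange type. Its solution has a square-root singularity where $4uv=(1+u)(1+v)$. Setting $u=\tau$ there gives (2). Near this curve $u$ is therefore analytic in $(y,W)$, with $u_W\ne0$.

At $W=0$ we have $p_W=q_W=0$. It follows that $R_W=0$ and $(u/s)_W=(1+v)u_W/(2s^2)\ne0$. By (3), $h_x$ is analytic in $(y,W)$ with a non-zero coefficient of $W$. So $h$ has no term in $W$ and a non-zero term in $W^3$. With Pringsheim's theorem this gives (a), and it gives (b) for $h$. Termwise integration in $T=\frac{x^2}4\int_0^yh(x,y')\,dy'$ shows that $T$ has the form $f_1+f_2W^5$, which completes (b).

All quantities in (c) increase with $x$, so we may take $x=r(y)$. Then $\tau\in[1/2,5/9]$, and (1)–(3) give $p=(3\tau-1)^2/(16\tau)\le1/20$ and
$$pQ_p=\frac{16(3\tau-1)^2(18\tau+1)}{81\tau(1+\tau)^2(9\tau+1)^2},\qquad qQ_q=\frac{(3\tau-1)^2(21\tau+17)}{81\tau^2(1+\tau)(3\tau+2)^2},$$
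$$\frac{xy^2}{1+xy}=\frac{3\tau-1}{(1+\tau)^2(9\tau+1)},\qquad \nu=\frac{(3\tau-1)(9\tau+5)}{27\tau(1+\tau)^2(3\tau+2)}.\tag{4}$$
Evaluating numerators at $5/9$ and denominators at $1/2$ gives $pQ_p\le0.03$ and $qQ_q\le0.035$. Since $p^2$ divides $Q$, we have $Q\le pQ_p/2\le0.015$. Now use $xh_x=y\,pQ_p$ and $yh_y=y(Q+pQ_p+qQ_q)$. Finally, both functions in (4) have positive logarithmic derivative on $[1/2,5/9]$, and $\nu<0.0501$ at $\tau=5/9$. ∎

**Lemma 4.** *An automorphism $\sigma\ne\mathrm{id}$ of a 3-connected planar graph maps at least half of the edges to different edges.*

*Proof.* It suffices to prove this for the edges at each vertex $w$, of which there are at least three. If $\sigma w\ne w$, only the edge $\{w,\sigma w\}$ can be invariant. If $\sigma w=w$, then $\sigma$ acts dihedrally on the edges at $w$. This action is non-trivial because $\sigma$ fixes no flag. So it fixes at most two of these edges and moves at least two. ∎

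## 3. The equations

This section recalls the standard decomposition [22, 23, 24, 4, 12] in the form we need.

### Objects

- A *rooted graph* is a connected planar graph with a root vertex. Its size is its number of vertices.
- A *limb* is a rooted graph with at least two vertices whose root is not a cut vertex. Its size excludes the root.
- A *network* is a connected graph with two ordered poles such that, once the poles are joined by an edge, it is planar and neither pole is a cut vertex. Its size excludes the poles.

Isomorphisms fix roots and poles. To *decorate* a graph is to attach a rooted graph at each vertex and replace each edge by a network.

A rooted graph is a root with a multiset of limbs. A network is *prime* if its poles are non-adjacent and their removal leaves a connected graph. Every network is a non-empty parallel composition of a multiset of primes and an optional edge. Each prime is of exactly one of two kinds.

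- A *series* network consists, uniquely, of a non-series network, a rooted graph and a network, joined in this order.
- A *polyhedral* network arises from a unique 3-connected planar graph with a directed edge. This edge is deleted, its ends become the poles, and all other vertices and edges are decorated.

Tutte's decomposition splits each 2-connected block canonically into *bricks*. A brick is a cycle or a 3-connected graph, and in the second case we call it a *core*. A *hinge* is a pair of vertices forming a real or virtual edge of a brick. The incidence graph of bricks and hinges is a tree, in which the nodes containing a given vertex form a subtree. A bridge counts as a block whose tree is a single hinge.

Connected planar graphs with a marked node are described as follows.

- With a marked core: decorated 3-connected planar graphs.
- With a marked cycle brick: cycles decorated using only non-series networks.
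- With a marked hinge: decorated edges whose network is neither prime nor a parallel composition of exactly two series networks.

### Series

To a class of objects we associate the series
$$E(z,t)=\sum_Gz^{|G|}\frac1{|\operatorname{Aut}G|}\sum_{\sigma\in\operatorname{Aut}G}t^{\operatorname{fix}\sigma}.$$
Here $\operatorname{fix}\sigma$ counts the fixed vertices among those that contribute to the size. Thus $E(z):=E(z,1)$ is the ordinary generating function. For networks, $\bar E$ is the analogous sum over networks admitting a pole-swapping automorphism, with the average taken over those automorphisms. Write $E_1=E(z,t)$, and $E_k=E(z^k,1)$ for $k\ge2$.

Let $A,L,D,S,H$ be the series of rooted graphs, limbs, networks, series networks and polyhedral networks. Let $C$ count connected planar graphs, and $B$ those with a marked block. Put $N=S+H$ and $F=D-S$, and likewise with bars. Pólya's multiset formula gives
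$$A=tz\exp\sum_{k\ge1}\frac{L_k}k,\tag{5}$$
$$1+D=2\exp\sum_{k\ge1}\frac{N_k}k,\qquad 1+\bar D=2\exp\Big(\sum_{k\text{ odd}}\frac{\bar N_k}k+\sum_{k\text{ even}}\frac{N_k}k\Big).\tag{6}$$
A symmetric series network has a vertex or a non-series network in the middle, so
$$S=AFD,\qquad\bar S=(A+A_2\bar F)D_2.\tag{7}$$

For $\sigma\in\operatorname{Aut}K$, define $w(K,\sigma)$ as a product over the cycles of $\sigma$. A vertex cycle of length $\ell$ contributes $A_\ell$. An edge cycle of length $\ell$ contributes $\bar D_\ell$ if $\sigma^\ell$ reverses its edges, and $D_\ell$ otherwise.

By Burnside's lemma, the decorations of $K$ have series $|\operatorname{Aut}K|^{-1}\sum_\sigma w(K,\sigma)$. The variable $t$ is accounted for correctly because fixed vertices lie only in decorations at positions fixed by $\sigma$, and a uniform automorphism inducing $\sigma$ acts on these decorations independently and uniformly. In rooted versions we sum over the appropriate $\sigma$ and omit the factors of undecorated positions. For cycle bricks we use $F$ in place of $D$.

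Separating the terms in which $K$ is 3-connected and $\sigma=\mathrm{id}$, we get
$$H=\tfrac12h(A,D)+\Sigma_H,\qquad\bar H=\Sigma_{\bar H}.\tag{8}$$
Here and below, each $\Sigma$ is the sum of the remaining Burnside terms. In such a term either $K$ is a cycle, or $K$ is 3-connected and $\sigma\ne\mathrm{id}$.

An automorphism of a finite tree that preserves the bipartition fixes exactly one more node than it fixes edges. Also, weighting each automorphism by its number of fixed marks turns the series of a class into the series of the marked class. We apply these two facts to the subtree at the root of a limb, to the tree of a block, and to the incidence tree of vertices and blocks. This gives the dissymmetry identities
$$L=A(P-SF-HD)+T_x(A,D)+\Sigma_L,\tag{9}$$
$$\begin{aligned}B&=\tfrac12A^2(P-SF-HD)+\tfrac12A_2(\bar P-\bar S\bar F-\bar H\bar D)+T(A,D)+\Sigma_B,\\ C&=A+B-AL.\end{aligned}\tag{10}$$
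The hinges are counted by $P=D-N-\frac12(S^2+S_2)$ and $\bar P=\bar D-\bar N-\frac12(\bar S^2+S_2)$, and the brick–hinge incidences by $SF+HD$. Marking a vertex gives
$$t\,\partial_tC=A.\tag{11}$$
As a check, these equations yield $A(z)=z+z^2+3z^3+11z^4+\cdots$ and $C(z)=z+z^2+2z^3+6z^4+\cdots$.

## 4. Two estimates

Let $\rho$ be the radius of convergence of $A(z)$. It is positive because there are only exponentially many planar graphs. Joining a new root to both poles of a network shows that
$$[z^n]D(z)\le2\,[z^{n+3}]A(z).\tag{12}$$
So all our series converge for $|z|<\rho$, $|t|\le1$. Put $a=A(\rho)$ and $d=D(\rho)$.

Each polyhedral network comes from one or two decorated rooted maps. A limb with a marked neighbour of the root is a network containing the pole edge, with a rooted graph attached at the second pole. Hence, coefficientwise at $t=1$,
$$\tfrac12h(A,D)\preceq H\preceq h(A,D),\qquad L\preceq\tfrac12A(1+D).\tag{13}$$

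**Lemma 5.** *We have $\rho\le a\le r(d)$, $ad\le1/20$ and $1<d<1.106$. Moreover,*
$$\frac{\rho A'(\rho)}a+\frac{\rho D'(\rho)}d\le2 .$$

*Proof.* Let $0<z<\rho$ and $t=1$. By (13), $h(A,D)$ is finite, so $A\le r(D)$. As long as $D\le4/3$, Lemma 3(c) applies and gives $z\le A\le AD\le1/20$.

Put $\kappa(z)=\sum_{k\ge1}z^{k-1}/k\le1.026$. We have $N(z^k)\le z^{k-1}N(z)$. By (7), $S=AD^2/(1+AD)$, so $N\le\nu(A,D)$ by (13). Then (6) gives
$$\log\frac{1+D}2\le\kappa(z)\,\nu(A,D)\le1.026\cdot0.0501,\tag{14}$$
and hence $D\le1.1055$. Since $D(0)=1$ and $D$ is continuous, this bound holds on all of $[0,\rho)$.

Let $\alpha=zA'/A$ and $\delta=zD'/D$. The inequalities (13) are coefficientwise, so they may be differentiated. With Lemma 3(c) and the formula for $S$, we obtain
$$zL'\le\frac{\alpha+\delta}{20},\qquad zS'\le\frac{D(\alpha+2\delta)}{20},\qquad zH'\le D(0.03\alpha+0.08\delta).$$
Differentiating (5) and (6) now gives
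$$\alpha\le1+\frac{zL'}{1-z}\le1+0.06(\alpha+\delta),\qquad\delta\le\frac{1+D}D\cdot\frac{zN'}{1-z}\le0.4(\alpha+\delta).$$
Thus $\alpha+\delta\le2$. Let $z\uparrow\rho$. ∎

Now regard $A$ and $X=(S,H,\bar S,\bar H)$ as independent variables. Regard all series with an index $k\ge2$ as known functions of $z$. They, and their sums in (5) and (6), converge for $|z|<\sqrt\rho$. By (6), $D,\bar D,F,\bar F$ become power series in $(z,X)$ with non-negative coefficients.

**Lemma 6.** *Each $\Sigma$ in (8)–(10) is a power series in $(z,A,X)$ with non-negative coefficients. It converges at a point whose coordinates all strictly exceed those of $(\rho,a,X(\rho))$.*

*Proof.* Choose $\eta>0$ with $(1+\eta)^3\le d^{1/4}$. Take $z=(1+\eta)\rho$ and $A=(1+\eta)a$. Take $X$ slightly above $X(\rho)$, so that $D,\bar D\le(1+\eta)d$. For $\ell\ge2$ we have $z^\ell\le\rho$, and therefore
$$A_\ell\le az^\ell/\rho\le A^\ell,\qquad\bar D_\ell\le D_\ell\le d\le d^{\ell/2}.$$
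Let $K$ be 3-connected with $i$ vertices and $j\ge i$ edges, and let $\sigma\ne\mathrm{id}$. By Lemma 4,
$$w(K,\sigma)\le(1+\eta)^{i+j}a^id^{\,j-j/4}\le(1+\eta)^{-j}a^id^j .$$
There are at most $m_{ij}$ such graphs, each with $O(j^2)$ choices of root and automorphism. Omitting the root factors changes the bound by a constant factor. The sum therefore converges, because $h(a,d)<\infty$.

For a cycle of length $j$, each term is $O\big(((1+\eta)^2ad)^j\big)$. These terms are summable since $ad\le1/20$. ∎

## 5. Proof of Theorem 1

Substitute (9) into (5). Then (5), (7) and (8) form a system
$$Y=\Phi(z,t,Y),\qquad Y=(A,X)\in\mathbb C^5 .$$
The last four components of $\Phi$ have non-negative coefficients and do not contain $t$.

By Lemma 5 and the bound $\operatorname{fix}\sigma\le|G|$, the series $Y(z,t)$ and its first derivatives converge absolutely for $|z|\le\rho$, $|t|\le1$. By Lemmas 3(c) and 6, so do $\Phi$ and its first derivatives at $(z,t,Y(z,t))$. We may therefore use the chain rule on this closed polydisc.

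**Step 1: $I-\Phi_Y$ is invertible when $|z|=\rho$ and $t=1$.**

Let $J(z)$ be the Jacobian of the last four equations with respect to $X$. Each of their right-hand sides has positive derivative in $A$ at $z=\rho$. (For $\bar H$, consider $K_4$ with the poles transposed.) Differentiating in $z$ gives $J(\rho)X'(\rho)<X'(\rho)$ in every coordinate. So $J(\rho)$ has spectral radius less than $1$. Since $|J(z)|\le J(\rho)$ entrywise, $I-J(z)$ is invertible on the whole circle.

Thus the range of $I-\Phi_Y$ projects onto the last four coordinates. Differentiating in $t$ gives
$$(I-\Phi_Y)\,\partial_tY=(A,0,0,0,0)^{\mathsf T},$$
and $A\ne0$ by (5). The range therefore also contains the first basis vector, so it is all of $\mathbb C^5$.

**Step 2: $a=r(d)$, and $\rho$ is the only singularity on $|z|=\rho$.**

Suppose $|z_0|=\rho$ and $|A(z_0)|<r(d)$. By Lemmas 3(a) and 6, $\Phi$ is analytic near $(z_0,1,Y(z_0))$. By Step 1 and the implicit function theorem, $Y(z)$ continues analytically to $z_0$. So does $C(z)$, by (10).

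This applies to every $z_0\ne\rho$, since $A=z+z^2+\cdots$ gives $|A(z_0)|<a$. By Pringsheim's theorem it cannot apply to $z_0=\rho$. Hence $a=r(d)$.

**Step 3: the expansion of $A$.**

Put $W=\sqrt{1-A/r(D)}$. By Lemma 3(b), near $(\rho,1,Y(\rho))$ the system is analytic in $z$, $t$, $Y$ and $\omega=W^3$. The first derivatives of $W^3$ vanish at that point, so treating $\omega$ as independent does not change the Jacobian. By Step 1,
$$Y=\mathcal Y(z,t,W^3)$$
for real $z<\rho$, $t\le1$ near $(\rho,1)$. Here $\mathcal Y$ is analytic, and its $z$- and $t$-derivatives at $(\rho,1,0)$ equal those of $Y$.

Substituting into the definition of $W$ gives $W^2=f(z,t,W^3)$ with $f$ analytic. We have $f_z<0$ and $f_t<0$, because $A$ and $D$ have positive derivatives in $z$ and $t$ while $r'<0$. Solving for $z$ gives
$$z=\rho(t)-b(t)W^2+O(W^3),\qquad\rho(1)=\rho,\quad\rho'(1)<0,\quad b(1)>0 .$$
Hence $W$ is an analytic function of $t$ and $Z=\sqrt{1-z/\rho(t)}$, vanishing at $Z=0$. Using (10) as well, we get convergent expansions
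$$A=\sum_{k\ge0}\alpha_k(t)Z^k,\qquad C=\sum_{k\ge0}\chi_k(t)Z^k$$
with coefficients analytic near $t=1$. Since $Y$ depends on $Z$ only through $Z^2$ and $W^3$, we have $\alpha_1\equiv0$.

We claim that $\alpha_3(1)\ne0$. Otherwise $A''(\rho)<\infty$, and then $D''(\rho)<\infty$ by (12). But (13) gives $2D''(\rho)\ge h_{xx}(a,d)A'(\rho)^2$, which is infinite by Step 2 and Lemma 3(a).

**Step 4: removing the root.**

We use the fixed-point variable $t$, as is done for trees and subcritical classes (compare [7]). Put $\mu=-t\rho'(t)/\rho(t)>0$, so that $t\,\partial_tZ=-\mu(1-Z^2)/(2Z)$. Comparing coefficients in (11) gives
$$\alpha_k=t\chi_k'-\tfrac\mu2\big((k+2)\chi_{k+2}-k\chi_k\big)\qquad(k\ge-1),$$
where $\alpha_{-1}=\chi_{-1}=0$. The cases $k=-1,1,3$ give in turn
$$\chi_1\equiv0,\qquad\chi_3\equiv0,\qquad\chi_5=-\frac{2\alpha_3}{5\mu}.$$
Set $t=1$ and $\gamma=1/\rho$. By Step 2 and the transfer theorem [8, Ch. VI], $c_n\sim c\,n^{-7/2}\gamma^n$ with $c=\chi_5(1)/\Gamma(-5/2)\ne0$.

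The series $\sum g_nz^n=\exp\sum_kC(z^k)/k$ is $e^{C(z)}$ times a function analytic for $|z|<\sqrt\rho$. The same theorem gives $g_n\sim g\,n^{-7/2}\gamma^n$ with $g=c\sum_{n\ge0}g_n\rho^n$.

**Step 5: the value of $\gamma$.**

The lower bound follows from [13]. For the upper bound, let $\tau$ be the parameter of $(a,d)$ in (2).

1. The bound $d<1.106$ gives $\tau>0.53$, so $S(\rho)>0.0436$ by (4).
2. Then $d\ge2e^{S(\rho)}-1>1.0891$, so $\tau<0.533$.
3. Hence $\rho\le a<0.0387$, $\kappa(\rho)<1.02$ and $\nu(a,d)<0.0483$.
4. The first inequality of (14) now gives $d<1.101$. So $\tau>0.531$ and $a>0.037577$.

By (5) and (13),
$$\rho\ge a\exp\big(-\kappa(\rho)\,a(1+d)/2\big)\ge ae^{-1.072a}>0.03609 .$$
Thus $\gamma<27.71$.

Finally, by Lemma 5, truncating $A$ and $D$ at degree $m$ changes their values on $[0,\rho]$ by at most $3/m$. The truncated version of $A(z)-r(D(z))$ has derivative at least $1$. Its zero therefore approximates $\rho$ with an explicit error $O(1/m)$. So $\rho$ is computable, and so are $d$ and $\tau$. ∎

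## 6. A Boltzmann sampler at the singularity

The two real constants in our program are $\rho$ and $\tau$. The numbers $a$ and $d$, and the values of $u$ and $v$ at $(a,d)$, are rational functions of $\tau$. We use two known tools.

**(T1)** Let $k\ge1$, $l\ge0$, $i=k+3$ and $j=k+l+4$. One trial of the sampler of Fusy, Poulalhon and Schaeffer [11, §§5–6], which we call $\mathrm{Core}(k,l)$, takes time $O(j)$. It either fails or returns a rooted 3-connected map with $i$ vertices and $j$ edges. Each such map has probability $1/b_{kl}$, where
$$b_{kl}=\frac3{(2k+1)(2l+1)}\binom{2l+1}k\binom{2k+1}l$$
counts rooted irreducible dissections of a hexagon. If there is no such map, the trial fails.

**(T2)** The cores of a planar graph [14], and its vertex orbits, the order of its automorphism group and an isomorphism code [5, 15], can be computed in linear time. We may require a bounded number of vertices to be fixed, by attaching long cycles of different lengths to them. A canonical labelling can be computed in polynomial time [6].

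Put $\beta_{kl}=b_{kl}a^id^j$, $\pi=v/(1+v)$ and $\pi'=u/(1+u)$. Since $ad=u/(1+v)^2$ and $d=v/(1+u)^2$,
$$\beta_{kl}=\frac{3a^3d^4(1+u)(1+v)}{(2k+1)(2l+1)}\;\mathbb P\big(\mathrm{Bin}(2l+1,\pi')=k\big)\;\mathbb P\big(\mathrm{Bin}(2k+1,\pi)=l\big).$$
When this is non-zero, $k+1$ and $l+1$ are both of order $j$. The first probability is then $O(j^{-1/2})$, so
$$\beta_{kl}=O(j^{-5/2})\;\mathbb P\big(\mathrm{Bin}(2k+1,\pi)=l\big).\tag{15}$$

**Lemma 7.** *In expected time $O(1)$ one can draw a rooted graph with law $\rho^{|G|}/a$, or a network with law $\rho^{|G|}/d$.*

*Proof.* A *template* is a graph in which some vertices and edges are *slots*, to be filled by rooted graphs and networks respectively.

- For rooted graphs there is one template, an edge at the root. Its slots are the edge and its other end.
- For networks the templates are the path of length two between the poles, and all rooted 3-connected maps with the root edge deleted. All edges and all non-pole vertices are slots.

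A template $\theta$ with $i'$ vertex slots and $j'$ edge slots has weight $\operatorname{wt}(\theta)=a^{i'}d^{j'}$, and we put $s(\theta)=i'+j'$. A *call* for a rooted graph or a network runs as follows.

1. Draw the *plan*. This is a Poisson process of templates of the relevant kind, with intensity $1.03\operatorname{wt}(\theta)$. In a network call, also toss a fair coin, and on tails add one spare network slot.
2. Fill every slot by an independent recursive call.
3. Discard a filled edge template if its network lacks the pole edge. Discard a filled path template if its first network is series. Every remaining filled template gives a limb or a prime network $U$. Keep it with probability $1/\operatorname{mult}(U)$, where $\operatorname{mult}(U)$ is the number of possible non-discarded filled templates that give $U$.
4. Replace each kept $U$ by $k\ge1$ copies with probability $\rho^{(k-1)|U|}/(1.03k)$, and by $k=0$ copies otherwise.
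5. For a rooted graph, glue the limbs at the root. For a network, compose the primes in parallel, and add the pole edge on heads. If the result is empty, return the spare network.

*Termination.* A call for a rooted graph has mean number of children $1.03\cdot2ad<0.11$. By Lemmas 3(c) and 5, a network call has mean number of children
$$\tfrac12+1.03\,(3ad^2+ah_x+dh_y)\le\tfrac12+1.03\cdot1.106\cdot0.26<0.8 .$$
The calls form a subcritical branching process with expected total size at most $5$.

*Correctness.* Suppose the recursive calls have the stated laws. After step 3, each $U$ occurs with intensity $1.03\rho^{|U|}$. After step 4, each pair $(U,k)$ with $k\ge1$ occurs with intensity $\rho^{k|U|}/k$. The total multiplicities are therefore independent geometric variables, and each multiset has probability proportional to $\rho^{\text{size}}$. This settles rooted graphs.

By (6), a network $G$ is produced directly with probability $\rho^{|G|}/(1+d)$, and the spare is used with probability $1/(1+d)$. The total probability of $G$ is $\rho^{|G|}/d$, as required.

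Now replace the calls at a given depth by exact samples. The output is then exact. It differs from the true output only if the process reaches that depth, and the probability of this tends to $0$ as the depth grows.

*Time.* To draw the map templates, draw a Poisson process of pairs $(k,l)$ with intensity $1.03\beta_{kl}/(a^2d)$, and run $\mathrm{Core}(k,l)$ on each pair. By (15), this process is a thinning of a Poisson number, of constant mean, of pairs with $\mathbb P(k\ge m)=m^{-3/2}$ and $l\sim\mathrm{Bin}(2k+1,\pi)$. Its expected cost is $O(1)$.

By (T2), $\operatorname{mult}(U)$ is computable in time $O(|U|)$. For a limb it is the number of orbits of neighbours of the root. For a series network it is $1$. For a polyhedral network, consider the two neighbours of the first pole that flank the root edge in the map. Then $\operatorname{mult}(U)$ is $1$ if they lie in one orbit of $\operatorname{Aut}U$, and $2$ otherwise.

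Call $\zeta=\max(k-1,0)\,|U|$ the *excess* in step 4. Given $U$, its mean is at most $\sum_{m\ge1}m\rho^m<1$. The size of an output is at most the number of calls plus the total excess, so it has bounded mean. Apart from drawing the plan, the work in a call is linear in its number of slots, the sizes of its children's outputs and its excesses. The expected total work is thus $O(1)$. ∎

## 7. Proof of Theorem 2

**Proposition 8.** *There are a constant $c_0>0$ and a procedure $\mathrm{Conn}(n)$ with expected time $O(n)$ that returns each connected planar graph on $n$ vertices with probability exactly $c_0n^{7/2}\rho^n$, and otherwise fails.*

*Proof.* We may assume that $n$ is large, since finitely many sizes can be handled by a table after decreasing $c_0$. Let $\Lambda$ be a constant chosen below, and put $\varepsilon=1/(8\Lambda)$.

Call a core *large* if it has more than $\varepsilon n$ edges. Let $\varphi(G)$ be the number of $\operatorname{Aut}G$-orbits of flags of large cores of $G$. We distinguish three types of graph:
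$$\text{I: }\varphi\ge\varepsilon n/2,\qquad\text{II: }\varphi=0,\qquad\text{III: }0<\varphi<\varepsilon n/2 .$$
For each type we give a procedure with expected time $O(n)$ that returns only graphs of that type, each with probability a known constant times $n^{7/2}\rho^n$. A suitable random choice among the three procedures then proves the proposition.

**Type I.** We use a two-parameter version of the leap generators of [10, 19], followed by an exact correction.

Using Lemma 7, draw $3$ rooted graphs and $4+l_0$ networks, where $l_0\sim\mathrm{Bin}(1,\pi)$. In round $k=1,2,\dots$, draw one more rooted graph and $1+l_k$ more networks, where $l_k\sim\mathrm{Bin}(2,\pi)$. Stop after the first round in which the total size is at least $n$.

We now have $i=k+3$ rooted graphs and $j=k+l+4$ networks, where $l=l_0+\dots+l_k$. Fail unless the total size is $n$ and $j>\varepsilon n$. Otherwise run $\mathrm{Core}(k,l)$ and, if it succeeds, decorate the map with the objects drawn, in a fixed order.

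Every round increases the total size, so the stopping rule excludes no outcome of size $n$. A given decorated rooted map of size $n$ with $j>\varepsilon n$ is therefore produced with probability
$$\mathbb P\big(\mathrm{Bin}(2k+1,\pi)=l\big)\cdot\frac{\rho^n}{a^id^j}\cdot\frac1{b_{kl}} .$$
This number is computable in time $O(n)$, and by (15) it is at least $c_1n^{5/2}\rho^n$ for a constant $c_1>0$. Reduce it to exactly that value by rejection.

Decorated rooted maps are the isomorphism classes of triples (graph, core, flag). So a graph $G$ now has probability $c_1\varphi(G)n^{5/2}\rho^n$. If $G$ has type I, accept it with probability $\varepsilon n/(2\varphi(G))$. Otherwise fail.

It remains to compute $\varphi(G)$. The cores have $O(n)$ edges in total, so only $O(1)$ of them are large. For a core $K$ with $j_K$ edges, every flag has the same stabiliser $\Gamma_K\le\operatorname{Aut}G$. It is the group fixing three consecutive vertices of a face of $K$, because distinct cores share at most two vertices. Hence
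$$\varphi(G)=\sum_{K\text{ large}}\frac{4j_K|\Gamma_K|}{|\operatorname{Aut}G|},$$
which (T2) computes in time $O(n)$. There are at most $n$ rounds, so the expected total time is $O(n)$.

**Type II.** We tilt the entire execution of the sampler of Lemma 7, including its discarded parts. Put $\lambda=\Lambda(\log n)/n$. Call a template *small* unless it comes from a map with more than $\varepsilon n$ edges. Small templates have $s(\theta)\le2\varepsilon n$. Together with (15), this gives
$$e^{\lambda s(\theta)}\le n^{1/4},\qquad\sum_{\theta\text{ small}}\operatorname{wt}(\theta)\,s(\theta)^2e^{\lambda s(\theta)}=O(n^{3/4}).\tag{16}$$

Make a call for a rooted graph and declare it *active*. A child of an active call is active if it fills the spare slot or a slot of a small template. All other calls run unchanged. In an active call we make two changes.

- Reweight the law of the plan by $e^{\lambda\xi}$, where $\xi$ is the number of active children. This multiplies the intensity of each small template by $e^{\lambda s(\theta)}$, and the odds of tails by $e^\lambda$.
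- For each $U$ from a small template, reweight the law of $k$ in step 4 by $e^{\lambda\zeta}$, where $\zeta$ is the excess.

By (16), the logarithm of the normalising constant of a plan is
$$\log\frac{1+e^\lambda}2+1.03\sum_{\theta\text{ small}}\operatorname{wt}(\theta)\big(e^{\lambda s(\theta)}-1\big)\le0.8\lambda+O(\lambda^2n^{3/4})\le0.85\lambda,$$
where the first term is absent for rooted graphs. The normalising constant in step 4 is at most
$$1+\sum_{m\ge1}\rho^m(e^{\lambda m}-1)\le e^{0.06\lambda}.$$

Suppose an execution has $n_*$ active calls, and the reweighted instances of step 4 have total excess $\zeta_*$. The values of $\xi$ sum to $n_*-1$. There are at most $n_*/2$ reweighted instances of step 4, since every template has at least two slots. So the ratio $\mathcal R$ of the original probability of the execution to its new probability satisfies
$$\mathcal R\le\exp\big(\lambda(0.88n_*-(n_*-1)-\zeta_*)\big)\le\exp\big(\lambda-0.1\lambda(n_*+\zeta_*)\big).$$

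Fail unless the output has $n$ vertices and no large core. In the remaining case only small templates contribute to the output, since a contributing map becomes a core of it. All contributing calls are therefore active, and $n_*+\zeta_*\ge n$. Hence $\mathcal R\le n^{1-\Lambda/10}$.

Accept with probability $n^{\Lambda/10-1}\mathcal R$. Summing over executions and using Lemma 7, each rooted graph of size $n$ without a large core now has probability $n^{\Lambda/10-1}\rho^n/a$. Forget the root, and accept with probability $a$ divided by the number of vertex orbits. Each graph of type II then has probability $n^{\Lambda/10-1}\rho^n$.

We bound the cost. By (16), the mean number of children is at most $0.9$ after tilting, and the mean excess is still bounded. A tilted plan is obtained by superposing $\lceil n^{1/4}\rceil$ untilted Poisson processes and thinning. The normalising constants in step 4 are explicit logarithmic series. Those of the plans need only the numbers $m_{ij}$ with $j\le n$, which (1) gives in polynomial time.

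The expected time is thus $O(n^{b_0})$, with an exponent $b_0$ **independent of $\Lambda$**. Choose $\Lambda=10(b_0+5)$. Run the procedure only with probability $n^{-b_0-1/2}$, and otherwise fail at once. The expected time becomes $O(1)$, and each graph of type II has probability $n^{7/2}\rho^n$.

**Type III.** These graphs have short descriptions. Let $K$ be a large core of $G$, and let $\Delta\le\operatorname{Aut}K$ be the group induced by its stabiliser in $\operatorname{Aut}G$. The flags of $K$ lie in $4j_K/|\Delta|<\varepsilon n/2$ orbits, so $|\Delta|>8$.

By Mani's theorem [17], $K$ can be drawn on the sphere so that $\Delta$ acts by isometries. The rotations in $\Delta$ form a group of order greater than $4$. Such a subgroup of $SO(3)$ contains a rotation $\sigma$ of order at least $3$, and the axis of $\sigma$ meets the sphere in vertices or faces.

Let $G_1,G_2$ be the rooted graphs attached at the two ends of the axis, taking a single vertex when an end lies in a face. Remove their non-root vertices from $G$. The remaining graph $G_0$ has $m>\varepsilon n/3$ vertices, and $|G_1|+|G_2|=n-m+2$.

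Draw one decoration from each $\sigma$-orbit and rotate it. This embeds $G_0$ invariantly under $\sigma$. The quotient is a planar map with at most $m$ edges, since $G_0$ has at most $3m$. The contour code of a spanning tree, with two kinds of parentheses, describes it in at most $4m$ bits. A further $O(\log n)$ bits give the length of this word, the order of $\sigma$ and the two branch points. These data determine $G_0$ as a cyclic branched cover.

So $G$ has a *code* $(m,\text{word},G_1,G_2)$, where the word is padded to length $4m+\lceil c_2\log n\rceil$ for a constant $c_2$. Decoding takes polynomial time. So does encoding, since $\sigma$ can be found by testing the $O(n)$ automorphisms of $K$. By encoding a canonical labelling of $G$, we assign one canonical code to each graph of type III.

Now draw $m$ uniformly from $\{1,\dots,n\}$, draw the word uniformly, and draw $G_1,G_2$ by Lemma 7. Fail unless the result is the canonical code of an $n$-vertex graph of type III. This is checked by decoding and encoding again. Since $\rho\le1/20$, a given graph of type III has the known probability
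$$n^{-1}2^{-4m-\lceil c_2\log n\rceil}\,\frac{\rho^{n-m+2}}{a^2}\ \ge\ n^{-O(1)}(5/4)^{\varepsilon n/3}\rho^n .$$
The expected time is $O(n^{b_1})$ for some constant $b_1$. Reduce the probability to exactly $n^{b_1+7/2}\rho^n$ by rejection, and run the procedure only with probability $n^{-b_1}$. ∎

**Connected graphs.** Repeat $\mathrm{Conn}(n)$ until it succeeds. The output is uniform. The success probability $c_0n^{7/2}\rho^nc_n$ is bounded below by Theorem 1. By Wald's identity the expected time is $O(n)$.

**All planar graphs.** Draw a Poisson number, of mean $3a$, of rooted graphs by Lemma 7. Forget their roots, and keep each with probability one over its number of vertex orbits. Replace each kept graph $U$ by $k\ge1$ copies with probability $2^k\rho^{(k-1)|U|}/(3k)$, and by none otherwise. As in Lemma 7, this takes expected time $O(1)$. It produces each planar graph $G'$ with probability proportional to $2^{\ell}\rho^{|G'|}$, where $\ell$ is the number of components of $G'$.

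Put $m=n-|G'|$. Fail if $m<1$ or if some component of $G'$ has more than $m$ vertices. Otherwise $n/m\le\ell+1$. Run $\mathrm{Conn}(m)$ and, if it succeeds, add its output to $G'$ to form $G$.

Let $f$ be the number of isomorphism types among the largest components of $G$. Accept with probability $c_3\,2^{-\ell}(n/m)^{7/2}/f$, where the constant $c_3>0$ satisfies $c_3(\ell+1)^{7/2}\le2^\ell$ for all $\ell\ge0$.

Each $G$ arises in exactly $f$ ways. So every planar graph on $n$ vertices is returned with the same probability, a constant times $n^{7/2}\rho^n$. A trial takes expected time $O(n)$ by (T2), and by Theorem 1 the expected number of trials is $O(1)$.

**Labelled graphs.** Give each isomorphism class the weight $1/|\operatorname{Aut}|$, and define $A,D,\rho,a,d$ from the resulting exponential series. Then
$$A=ze^L,\qquad1+D=2e^N,\qquad S=AFD,\qquad H=\tfrac12h(A,D),$$
and (12) and (13) still hold. Lemma 5 therefore holds with the same proof. The equality $a=r(d)$ and the asymptotic counts are in [13].

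Run the same algorithms with three changes.

- In every copying step, treat an outcome $k\ge2$ as $k=0$.
- Count neighbours, vertices, flags and largest components in place of their orbits or isomorphism types. In particular, $\operatorname{mult}(U)=2$ for every polyhedral network, and type III is empty.
- Label the output by a uniform random permutation.

A Poisson process with intensity $\rho^{|U|}/|\operatorname{Aut}U|$ gives each multiset its correct weight. By the orbit–stabiliser theorem, the marked versions of an object have total weight equal to its weight times its number of marks. Hence each output probability computed above is multiplied by $1/|\operatorname{Aut}|$, and the time bounds are unchanged. After the random labelling, the output is uniform. ∎
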